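\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main result}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}

\title[Coarsening for planar vortices]{On coarsening for the gradient flow of planar vortices with annihilation}
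\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the motion law of the Ginzburg--Landau heat flow for $N$ point vortices of both signs, in which opposite vortices annihilate when they collide. For random initial positions with bounded entropy and energy per vortex, we prove that the expected fraction of survivors at time $t$ is at most $C(\log t)^{-\alpha}$, where $C$ and $\alpha>0$ do not depend on $N$. No such bound holds for all deterministic data. The proof combines Liouville's theorem through collisions with a dissipation estimate and a bound for the volume of almost stationary configurations.
\end{abstract}

\maketitle

\section{Introduction}

Points $z_1,\dots,z_N\in\C$ with charges $q_j\in\{-1,1\}$ move by the \emph{vortex gradient flow} if
\begin{equation}\label{eq:flow}
\dot z_j=v_j:=\sum_{k\neq j}q_jq_k\,\frac{z_j-z_k}{|z_j-z_k|^2},\qquad j=1,\dots,N.
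\end{equation}
Equal charges repel and opposite charges attract. When two opposite charges meet, both are removed. This system describes defects in planar ordered media, screw dislocations in crystals, and overdamped Coulomb charges. A basic question is whether a large neutral system \emph{coarsens}, that is, whether the fraction of surviving vortices tends to zero on a time scale independent of $N$. The obstacle is the presence of stationary patterns of positive density, such as the infinite checkerboard, near which the flow may stall.

The law \eqref{eq:flow} was derived from the Ginzburg--Landau heat flow, up to the first collision, by Lin \cite{Lin} and by Jerrard and Soner \cite{JS}. Serfaty \cite{S07} and Bethuel, Orlandi and Smets \cite{BOS} continued the analysis past collisions. In these works the number of vortices is bounded. For vortices of one sign, the limit $N\to\infty$ was obtained by Duerinckx \cite{Due} and Serfaty \cite{S20}. Much less is known for two signs. Ambrosio, Mainini and Serfaty \cite{AMS} studied a continuum model, and Garroni, van Meurs, Peletier and Scardia \cite{GMPS} treated regularized interactions without annihilation. On the line, where a comparison principle is available, van Meurs, Peletier and Po\v z\'ar \cite{MPP} passed to the limit with annihilation. For the planar system with Brownian noise, van Meurs, Peletier and Slangen \cite{MPS} proved a mean-field limit without annihilation, and van Meurs and Tardy \cite{MT} proved strong well-posedness with annihilation.

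In physics, the decay of the vortex density is a standard problem of phase ordering \cite{Bray}. Scaling arguments and simulations, for instance those of Toyoki \cite{Toy} and of Ispolatov and Krapivsky \cite{IK}, suggest a density of order $1/t$ for random data. Rigorous work on coarsening rates mostly goes in the opposite direction: the method of Kohn and Otto \cite{KO} shows that a system cannot coarsen too fast. A proof that it does coarsen has to exclude stalling, and can therefore apply only to typical data. In a fixed dimension, a gradient flow almost surely avoids strict saddles \cite{LSJR}, but it may need a time that is exponential in the dimension to pass them \cite{Du}. To our knowledge, no decay estimate uniform in $N$ was known for \eqref{eq:flow}.

\medskip
In this paper we prove such an estimate. The force is not regularized and there is no noise in the dynamics. Let $N$ be even, let $\sum_jq_j=0$, and let $n(t)$ be the number of vortices alive at time $t$. We place the vortices in a region of area comparable to $N$, so that their typical spacing is of order one. Our results can be summarized as follows (see Theorems \ref{thm:wp}, \ref{thm:main1} and \ref{thm:main2}, and Proposition \ref{prop:initial}).

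\begin{theorem*}
There are universal constants $\alpha\in(0,1)$ and $C>0$ with the following property. Suppose that the initial positions are random, with entropy at most $H_0N$ and mean energy at most $K_0N$ in the sense of {\rm(A1)} and {\rm(A2)} below. Then
\begin{enumerate}
\item almost surely the flow is defined for all times, and every collision involves exactly two opposite vortices;
\item for every $t>1$,
\[
\frac{\EE\, n(t)}{N}\le C\left(\frac{H_0+\log K_0}{\log t}\right)^{\alpha}.
\]
\end{enumerate}
In contrast, there are deterministic configurations of bounded density and bounded energy per vortex for which no collision occurs before time $c\sqrt N$.
\end{theorem*}

The theorem answers the question of whether random data coarsen. It does not give the predicted rate $1/t$, which remains open. It also concerns the motion law only, and not the Ginzburg--Landau equation at a fixed core size.

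The starting point is that \eqref{eq:flow} has two structures. It is the gradient flow of
\[
E(z):=-\sum_{j<k}q_jq_k\log|z_j-z_k|,
\]
so that most vortices are slow at most late times. Since $E$ is harmonic, it also preserves Lebesgue measure between collisions. Hence it cannot carry a large set of initial data into the thin set of almost stationary configurations, unless many vortices disappear on the way. Liouville's theorem for gradient flows of harmonic potentials is familiar from gravitational allocation \cite{NSV,CPPR}. Three new ingredients are needed here. (i) We extend Liouville's theorem through arbitrarily many collisions, at a cost which is exponential in $N$. (ii) We bound the volume of almost stationary configurations without any separation assumption, by showing that the matrix $((z_j-z_k)^{-2})$ always has a large minor of size proportional to the number of points. (iii) We bound the dissipation per vortex uniformly in $N$, although $E$ tends to $-\infty$ at every collision.

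The paper is arranged as follows. Section \ref{sec:prelim} fixes the notation and the assumptions, and gives examples of initial data. In Section \ref{sec:wp} we construct the flow for almost every initial configuration. Section \ref{sec:volume} contains the volume estimates (i) and (ii), and Section \ref{sec:energy} contains the energy estimate (iii). The main result is proved in Section \ref{sec:main}.

\section{Notation, definitions and assumptions}\label{sec:prelim}

\subsection*{Basic notation}
We identify the plane with $\C$, write $x\cdot y=\operatorname{Re}(x\bar y)$, and denote by $B_r(x)$ the open disc of radius $r$ about $x$. The letters $C$ and $c$ stand for positive universal constants, which may change from line to line. Numbered constants are universal and fixed.

A set $I\subset\{1,\dots,N\}$ is \emph{neutral} if $\sum_{j\in I}q_j=0$. We let $\Omega_I\subset\C^I$ be the set of configurations of distinct points, and we put
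\[
\gamma(x):=\frac1{\pi N}e^{-|x|^2/N},\qquad \dd\Gamma_I:=\prod_{j\in I}\gamma(z_j)\dd z_j,\qquad \Gamma:=\Gamma_{\{1,\dots,N\}}.
\]
Since $\gamma\le 1/(\pi N)$, every set $Y\subset\C$ with at most $2N$ points satisfies
\begin{equation}\label{eq:five}
\int_\C\frac{\gamma(x)}{\min\{1,\dist(x,Y)\}}\dd x\le 1+2N\cdot\frac{2\pi}{\pi N}=5 .
\end{equation}
For $z\in\Omega_I$ let $r_j:=\min\{1,\min_{k\ne j}|z_j-z_k|\}$, and define $r_j^+$ in the same way using only indices $k>j$. If $r_j<r_j^+$, then $z_j$ has a nearest neighbor $z_k$ with $k<j$, and $r_k^+\le r_j$. A point in the plane is a nearest neighbor of at most six others, so $\sum_j\log(1/r_j)\le7\sum_j\log(1/r_j^+)$. Integrating in increasing order of the indices and using \eqref{eq:five}, we obtain
\begin{equation}\label{eq:rj}
\int\prod_{j\in I}r_j^{-1/7}\dd\Gamma_I\le5^{|I|}.
\end{equation}

\subsection*{Singular values}
For a $k\times k$ matrix $\mathsf A$, let $s_1(\mathsf A)\ge\dots\ge s_k(\mathsf A)$ be its singular values and let $\cN(\mathsf A,s)$ be the number of those larger than $s$. We use three standard facts, see \cite{Bha}.
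\begin{itemize}
\item[(S1)] $\cN(\mathsf A+\mathsf B,s+s')\le\cN(\mathsf A,s)+\cN(\mathsf B,s')$, and multiplication on either side by a matrix of norm at most one does not increase $\cN(\cdot,s)$.
\item[(S2)] $\cN(\mathsf A,s)\le s^{-2}\sum_{i,j}|\mathsf A_{ij}|^2$.
\item[(S3)] $s_1(\mathsf A)\cdots s_j(\mathsf A)$ is at most $\binom kj$ times the largest modulus of a $j\times j$ minor of $\mathsf A$. Indeed, this product is the norm of the $\binom kj\times\binom kj$ matrix of minors.
\end{itemize}

\subsection*{The flow with annihilation}
Let $I\neq\emptyset$ be neutral. For $z\in\Omega_I$, let $\phi_t(z)$, $0\le t<\tau(z)$, be the maximal solution in $\Omega_I$ of \eqref{eq:flow}, with the sum restricted to $I$. Symmetrization gives the virial identity
\begin{equation}\label{eq:virial}
\frac{\mathrm d}{\mathrm dt}\sum_{j\in I}|z_j|^2=\sum_{j\ne k}q_jq_k=-|I|.
\end{equation}
In particular $\tau(z)\le\sum_j|z_j|^2$.

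\begin{definition}
The solution \emph{ends in a simple collision} if $\phi_t(z)$ has a limit as $t\uparrow\tau(z)$ in which exactly one pair of points coincides, and these two points carry opposite charges. In that case we delete the pair and restart the flow from the remaining points. We call $z$ \emph{regular} if this procedure can be continued until no vortex is left.
\end{definition}

For regular data we label the collisions by $p$, and denote their times and places by $t_p$ and $x_p$. The two vortices of collision $p$ are \emph{alive} for $t<t_p$. We write $z(t)$ for the configuration of the vortices alive at time $t$.

Let $d_p$ be the minimum of $1$ and the distance from $x_p$ to the set consisting of $z(t_p)$ and all points $x_{p'}$ with $p'\neq p$. Define $d_p^+$ in the same way using only collisions $p'$ later than $p$. If $d_p<d_p^+$, then a nearest collision point to $x_p$ is an earlier one, $x_{p'}$, and $d_{p'}^+\le d_p$. As above, it follows that
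\begin{equation}\label{eq:dp}
\sum_{t_p\le t}\log\frac1{d_p}\le7\sum_{t_p\le t}\log\frac1{d_p^+}\qquad\text{for all }t>0.
\end{equation}

\subsection*{Assumptions on the initial data}
Let $\chi:=\pi^{-1}\one_{B_1(0)}$ and $\kappa:=\chi*\frac1x$, so that $\kappa(x)=\bar x$ for $|x|\le1$ and $\kappa(x)=1/x$ for $|x|\ge1$. Up to complex conjugation,
\[
\cE(x):=\sum_jq_j\kappa(x-z_j)
\]
is the field of the charges smeared over unit discs. By neutrality it belongs to $L^2(\C)$. We measure the energy of an initial configuration by
\[
\cK(z):=N+\int_\C|\cE|^2\dd x+\sum_{j\ne k}\log^+\frac6{|z_j-z_k|}.
\]
For random initial data we assume that there are $H_0,K_0\ge1$ such that
\begin{itemize}
\item[(A1)] the law of $z$ has a density $f$ with respect to $\Gamma$, and $\int f\log f\dd\Gamma\le H_0N$;
\item[(A2)] $\EE\,\cK(z)\le K_0N$.
\end{itemize}
The following examples are verified in the Appendix.

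\begin{proposition}\label{prop:initial}\leavevmode
\begin{enumerate}
\item Let $K\ge1$ and let $a\in\C^N$ satisfy
\begin{equation}\label{eq:a}
\min_{j\ne k}|a_j-a_k|\ge1,\qquad\max_j|a_j|^2\le KN,\qquad\cK(a)\le KN.
\end{equation}
Displace the points independently and uniformly in discs of radius $\varepsilon\in(0,\frac14]$, and relabel each species at random. Then {\rm(A1)} and {\rm(A2)} hold with $H_0=CK+2\log(1/\varepsilon)$ and $K_0=CK$.
\item Independent points with density $\gamma$ satisfy {\rm(A1)} and {\rm(A2)} with $H_0=1$ and $K_0=C\log N$.
\item For every $N=2m^2$ with $m\ge2$, there is a configuration satisfying \eqref{eq:a} with $K=C$ for which $\tau(a)\ge c\sqrt N$.
\end{enumerate}
\end{proposition}

\section{Well-posedness of the flow \eqref{eq:flow}}\label{sec:wp}

We have $\bar v_j=\sum_{k\ne j}q_jq_k/(z_j-z_k)$, which is holomorphic on $\Omega_I$. The vector field $v$ is therefore divergence free, and the injective map $\phi_t$ preserves Lebesgue measure on $\{\tau>t\}$. We first use this to exclude complicated collisions, following the classical argument of Saari \cite{Saari} and Aizenman \cite{Aiz}.

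\begin{lemma}\label{lem:simple}
For almost every $z\in\Omega_I$, the solution ends in a simple collision.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\C^I$ be the set where two different pairs of points coincide. It is a finite union of subspaces of real codimension four, and it is empty if $|I|=2$. Since $|v|\in L^{3/2}_{loc}$ and $\dist(\cdot,\Sigma)^{-1}\in L^3_{loc}$, the function $\psi:=|v|\,(1+\dist(\cdot,\Sigma)^{-1})$ is locally integrable. By \eqref{eq:virial}, the ball $\mathbb B=\{\sum|z_j|^2\le R\}$ is forward invariant and $\tau\le R$ on it. Hence
\[
\int_{\mathbb B}\int_0^{\tau(z)}\psi(\phi_t(z))\dd t\dd z\le R\int_{\mathbb B}\psi\dd z<\infty.
\]
Thus almost every trajectory has finite length and stays at a positive distance from $\Sigma$. Its limit is not in $\Omega_I$, so exactly one pair $j,k$ coincides there. Near the final time, $w=z_j-z_k$ satisfies
\begin{equation}\label{eq:w}
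\frac{\mathrm d}{\mathrm dt}|w|^2=4q_jq_k+O(|w|),
\end{equation}
which forces $q_jq_k=-1$.
\end{proof}

The next lemma says that phase volume flows into a collision at a bounded rate. The underlying flux computation goes back to Langevin \cite{Lan}.

\begin{lemma}\label{lem:flux}
Let $\Omega^{jk}\subset\Omega_I$ be the set of data whose solution ends in a simple collision of $j$ and $k$. Let $x(z)$ be the place of this collision, and let $z'(z)\in\Omega_{I'}$, $I'=I\setminus\{j,k\}$, be the remaining configuration. Then every Borel function $h\ge0$ satisfies
\[
\int_{\Omega^{jk}}h\big(\tau(z),x(z),z'(z)\big)\dd z\le4\pi\int_0^\infty\!\!\int_\C\int_{\C^{I'}}h(t,x,z')\dd z'\dd x\dd t .
\]
\end{lemma}

\begin{proof}
This is an inequality between measures, so we may assume that $h$ is continuous with compact support. By \eqref{eq:w}, the trajectory of $z\in\Omega^{jk}$ spends a time $(1+o(1))\varepsilon^2/4$ in $\{|w|\le\varepsilon\}$, immediately before $\tau(z)$. Hence
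\[
h(\tau,x,z')=\lim_{\varepsilon\to0}\frac4{\varepsilon^2}\int_0^{\tau}h\big(t,z_j(t),(z_i(t))_{i\in I'}\big)\one_{\{|w(t)|\le\varepsilon\}}\dd t .
\]
Integrate over $z$, apply Fatou's lemma, and for each $t$ change variables by $\phi_t$. The substitution $(z_j,z_k)\mapsto(z_j,w)$ has Jacobian one, and the integral over $w$ contributes $\pi\varepsilon^2$.
\end{proof}

\begin{theorem}\label{thm:wp}
For every neutral $I$, almost every $z\in\Omega_I$ is regular.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:flux}, the preimage of a null set under $z\mapsto z'(z)$ is null. The claim follows from Lemma \ref{lem:simple} by induction on $|I|$.
\end{proof}

\section{Volume estimates}\label{sec:volume}

In this section we show that the flow cannot concentrate measure too strongly, and that the almost stationary configurations have very small measure.

\subsection{Liouville's theorem through collisions}

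\begin{proposition}\label{prop:liouville}
Let $\Phi\ge0$ be a Borel function on the disjoint union of the sets $\Omega_I$, $I$ neutral, such that $\int\Phi\dd\Gamma_I\le1$ for each $I$ (so $\Phi(\emptyset)\le1$). Then, for every $t>0$,
\[
\int\Phi(z(t))\prod_{t_p\le t}\frac1{(1+t_p)^2\,d_p^+}\dd\Gamma\le e^{5N}.
\]
\end{proposition}

\begin{proof}
For $0\le s\le t$ and neutral $I$, start the flow at time $s$ from $z\in\Omega_I$. Consider the integral of the same expression against $\Gamma_I$, restricted to the data with exactly $m$ collisions in $(s,t]$. Let $a_m(s)$ be the maximum of this integral over $I$.

By \eqref{eq:virial}, the weight $\prod_j\gamma(z_j)$ increases along the flow. Together with the preservation of volume, this gives $a_0(s)\le1$.

Let $m\ge1$. There are at most $N^2/4$ choices for the first colliding pair. Fix one, and let $(s',x,z')$ be the time of this collision, its place, and the remaining configuration. The initial weight is at most $\gamma(x)^2\prod_i\gamma(z_i')$. The later evolution depends only on $(s',z')$. Apart from the weight, the variable $x$ enters only through the number $d_p^+$ of the first collision. This number equals $\min\{1,\dist(x,Y)\}$ for a set $Y$ which is determined by $z'$ and has at most $2N$ points. We apply Lemma \ref{lem:flux} and integrate first in $x$, using \eqref{eq:five}, and then in $z'$. This yields
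\[
a_m(s)\le\frac{N^2}4\cdot4\pi\cdot\frac5{\pi N}\int_s^t\frac{a_{m-1}(s')}{(1+s')^2}\dd s'=5N\int_s^t\frac{a_{m-1}(s')}{(1+s')^2}\dd s'.
\]
By induction, $a_m(s)\le\frac1{m!}\big(5N\int_s^t(1+s')^{-2}\dd s'\big)^m\le(5N)^m/m!$. Summing over $m$ completes the proof.
\end{proof}

\subsection{A large minor}
For disjoint finite sets $A,B\subset\C$ of equal size, define
\[
\mathsf C_{A,B}:=\Big(\frac1{a-b}\Big)_{a\in A,\,b\in B},\qquad
\mathsf D_{A,B}:=\Big(\frac1{(a-b)^2}\Big)_{a\in A,\,b\in B}.
\]
The second matrix is, up to signs and conjugation, a block of the linearization of \eqref{eq:flow}. The first has an explicit determinant. The next proof uses two devices from numerical linear algebra, namely submatrices of maximal volume \cite{GT} and displacement equations \cite{BT}.

\begin{lemma}\label{lem:block}
Any $2k$ distinct points in a unit square can be split into sets $A$ and $B$ of size $k$ such that $\cN(\mathsf D_{A,B},\sqrt k/40)\ge k/4$.
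\end{lemma}

\begin{proof}
Let $\Pi(A,B):=|\det\mathsf C_{A,B}|$, with $\Pi(\emptyset,\emptyset)=1$. By Cauchy's formula, for two further points $x$ and $y$,
\[
\Pi(A\cup\{x\},B\cup\{y\})=\frac{\Pi(A,B)}{|x-y|}\prod_{a\in A}\frac{|x-a|}{|y-a|}\prod_{b\in B}\frac{|y-b|}{|x-b|}.
\]
Exchanging $x$ and $y$ inverts the two products. So one of the two ways of adding the pair multiplies $\Pi$ by at least $1/|x-y|$. Moreover, among any $2i$ points of a unit square there are two at distance at most $2/\sqrt i$. To see this, divide the square into $(\lceil\sqrt{2i}\,\rceil-1)^2<2i$ equal squares.

Choose the splitting $(A,B)$ which maximizes $\Pi$, and write $\mathsf C=\mathsf C_{A,B}$ and $\mathsf D=\mathsf D_{A,B}$. Let $A'\subset A$ and $B'\subset B$ have size $k-j$. Add the other $2j$ points to $(A',B')$ two at a time, always taking a closest remaining pair in its better orientation. By maximality,
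\[
\Pi(A,B)\ge2^{-j}\sqrt{j!}\;\Pi(A',B').
\]
By Jacobi's formula for complementary minors, every $j\times j$ minor of $\mathsf C^{-1}$ therefore has modulus at most $2^j/\sqrt{j!}\le(2\sqrt{e/j})^j$. Take $j=\lceil k/2\rceil$, so that $\binom kj\le4^j$. Then (S3) gives $s_j(\mathsf C^{-1})\le8\sqrt{e/j}\le19/\sqrt k$, and hence
\[
\cN(\mathsf C,\sqrt k/20)\ge k-j+1\ge k/2 .
\]
Finally, place the origin at the center of the square. Then $\mathsf C=\operatorname{diag}(a)\,\mathsf D-\mathsf D\operatorname{diag}(b)$, where both diagonal matrices have norm at most one. By (S1), $\cN(\mathsf C,\sqrt k/20)\le2\,\cN(\mathsf D,\sqrt k/40)$.
\end{proof}

\begin{lemma}\label{lem:minor}
There is $c_0\in(0,1)$ with the following property. Any set of $n\ge2$ distinct points in a square of side $\ell\sqrt n$ contains disjoint subsets $A$ and $B$ of the same size $m\ge c_0n$ such that
\[
|\det\mathsf D_{A,B}|\ge(c_0/\ell^2)^m .
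\]
\end{lemma}

\begin{proof}
Divide the square into $\lfloor\sqrt{n/2}\rfloor^2$ equal cells. Their side is at most $3\ell$. By scaling, we may assume that it equals one, and we then look for a minor of size $m\ge cn$ and modulus at least $c^m$.

Discard one point from each cell containing an odd number of points. At least $n/2$ points remain, say $2k_Q$ in the cell $Q$. Let $R\ge2$ be an integer, and color the cells periodically with period $R$ in both directions. For one of the $R^2$ colors we have $k:=\sum_Qk_Q\ge n/(4R^2)$. From now on $Q$ runs over the cells of this color with $k_Q\ge1$.

Split the points of each $Q$ into $A_Q$ and $B_Q$ by Lemma \ref{lem:block}, and let $\mathsf D:=\mathsf D_{\cup A_Q,\cup B_Q}$. Multiply the rows and the columns belonging to $Q$ by $k_Q^{-1/4}$. Write the resulting matrix as $\mathsf D_0+\mathsf D_1$, where $\mathsf D_0$ consists of the diagonal blocks. Lemma \ref{lem:block} gives $\cN(\mathsf D_0,1/40)\ge k/4$. The sum of the squared moduli of the entries of $\mathsf D_1$ is at most
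\[
\sum_{Q\ne Q'}\frac{\sqrt{k_Qk_{Q'}}}{\dist(Q,Q')^4}\le\sum_Qk_Q\sum_{Q'\ne Q}\frac1{\dist(Q,Q')^{4}}\le\frac{Ck}{R^4}.
\]
By (S2), we can fix a universal $R$ such that $\cN(\mathsf D_1,1/80)\le k/8$. Then (S1) yields
\[
m:=\cN(\mathsf D,1/80)\ge\cN(\mathsf D_0+\mathsf D_1,1/80)\ge k/8 .
\]
By (S3), some $m\times m$ minor of $\mathsf D$ has modulus at least $2^{-k}80^{-m}\ge(2^8\cdot80)^{-m}$.
\end{proof}

\subsection{Almost stationary configurations}
Set $\beta:=c_0/16$. For $t\ge1$, let $\cS_t$ be the set of neutral configurations with $n\ge8$ vortices, at least $n/2$ of which satisfy
\begin{equation}\label{eq:slow}
|v_j|\le t^{-1/4}\qquad\text{and}\qquad|z_j|^2\le\beta\,t^{1/8}n .
\end{equation}

\begin{proposition}\label{prop:thin}
If $I$ is neutral and $|I|=n$, then $\Gamma_I(\cS_t\cap\Omega_I)\le3^nt^{-\beta n}$.
\end{proposition}

\begin{proof}
Let $z\in\cS_t\cap\Omega_I$. There are $n'\ge n/4$ vortices of one sign which satisfy \eqref{eq:slow}. They lie in a square of side $\ell\sqrt{n'}$, where $\ell^2=16\beta t^{1/8}=c_0t^{1/8}$. Lemma \ref{lem:minor} gives disjoint index sets $A,B\subset I$ of size $m\ge c_0n/4$, all of whose elements have the same charge, such that
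\begin{equation}\label{eq:AB}
|v_j|\le t^{-1/4}\quad\text{for } j\in A,\qquad\big|\det\big((z_j-z_i)^{-2}\big)_{j\in A,\,i\in B}\big|\ge t^{-m/8}.
\end{equation}
There are at most $3^n$ choices of $(A,B)$. Fix one, fix the positions $z_j$ for $j\notin B$, and regard $w=(z_i)_{i\in B}$ as the variable. For $j\in A$ we have $\bar v_j=G_j(w)+\text{const}$, where
\[
G_j(w):=\sum_{i\in B}\frac1{z_j-w_i}=\frac{P_w'(z_j)}{P_w(z_j)},\qquad P_w(x):=\prod_{i\in B}(x-w_i).
\]
The determinant in \eqref{eq:AB} is the complex Jacobian of $G=(G_j)_{j\in A}$.

We claim that each $\xi\in\C^A$ has at most $m!$ preimages at which this Jacobian is nonzero. As in Stieltjes' treatment of electrostatic equilibria \cite[Section 6.7]{Sze}, the equation $G(w)=\xi$ is linear in the polynomial: it says that $P_w'(z_j)=\xi_jP_w(z_j)$ for all $j\in A$. The monic polynomials of degree $m$ satisfying these conditions form an affine space. If it has positive dimension, then by continuity of the roots no preimage of $\xi$ is isolated, so the Jacobian vanishes at all of them. Otherwise all preimages are permutations of one another. This proves the claim.

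The real Jacobian of $G$ is the squared modulus of the complex one. By the area formula, the set of $w$ satisfying \eqref{eq:AB} has Lebesgue measure at most $m!\,(\pi t^{-1/2})^m\,t^{m/4}$. Since $\gamma\le1/(\pi N)$ and $m!\le N^m$, its $\Gamma_B$-measure is at most $t^{-m/4}\le t^{-\beta n}$. It remains to integrate over the other positions and to sum over $(A,B)$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

This section is deterministic. We fix a regular initial configuration, a time $T\ge2$ which is not a collision time, and numbers $K,\Lambda\ge1$ such that
\begin{equation}\label{eq:hyp}
\cK(z(0))\le KN,\qquad\sum_{t_p\le T}\log\frac1{d_p}+\sum_{j\text{ alive at }T}\log\frac1{r_j(T)}\le\Lambda N .
\end{equation}
Only collisions with $t_p\le T$ are considered. After collision $p$ we leave its two vortices at rest at $x_p$. Their fields cancel, so this does not affect $\cE$ or the other velocities. Our aim is the following bound.

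\begin{proposition}\label{prop:diss}
Under the assumptions \eqref{eq:hyp},
\[
\int_0^T\sum_{j=1}^N\min\{1,|v_j|^2\}\dd t\le CN(K+\Lambda+\log T).
\]
\end{proposition}

\subsection{Bounds for the energy}
We begin with Onsager's smearing argument \cite{Ons}.

\begin{lemma}\label{lem:onsager}
Every neutral configuration of $n$ distinct points satisfies
\[
E\ge-\frac12\sum_j\log\frac1{r_j}-n,\qquad
\Big|2E-\frac1{2\pi}\int|\cE|^2\dd x\Big|\le Cn+C\sum_{j\ne k}\log^+\frac6{|z_j-z_k|}.
\]
\end{lemma}

\begin{proof}
For a bounded, compactly supported real density $\mu$ with zero integral,
\[
-\iint\log|x-y|\,\mu(x)\mu(y)\dd x\dd y=\frac1{2\pi}\int\Big|\mu*\frac1x\Big|^2\dd x\ge0 .
\]
First spread each charge uniformly over the disc $B_{r_j/2}(z_j)$. These discs are disjoint, so the left-hand side equals $2E+\sum_j(\log(2/r_j)+\frac14)$. This gives the first claim. Next spread the charges over unit discs. The function $\chi*\chi*\log|\cdot|$ equals $\log|x|$ for $|x|\ge2$ and is bounded for $|x|\le2$, which gives the second claim.
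\end{proof}

\subsection{Energy balance through collisions}
Let $j$ and $j'$ be the two vortices of collision $p$. For $t<t_p$, let $\rho_p:=|z_j-z_{j'}|$ and let
\[
F_j:=v_j+\frac{z_j-z_{j'}}{\rho_p^2}
\]
be the force exerted on $j$ by all vortices other than $j'$. Define $F_{j'}$ likewise. Put $I_p(s):=[t_p-s,t_p)\cap[0,\infty)$, and let $\sigma_p$ be the largest number of the form $s=2^{-i}$, with $i\ge10$ an integer, such that
\begin{equation}\label{eq:sigma}
|F_j|,\ |F_{j'}|\le s^{-1/4}\qquad\text{on }I_p(s).
\end{equation}
It exists because the collision is simple. We call $j$ and $j'$ \emph{terminal} during $I_p(\sigma_p)$, and we set
\[
\Theta:=\frac1N\sum_p\log\frac1{\sigma_p},\qquad Y:=T(K+\Lambda+\Theta).
\]
We first bound the dissipation in terms of $\Theta$. We then show that $\Theta$ is bounded by the \emph{logarithm} of the resulting quantities, which closes the estimate.

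\begin{lemma}\label{lem:balance}
We have
\begin{align}
\int_0^T\sum_j\min\{1,|v_j|^2\}\dd t&\le CN(K+\Lambda+\Theta),\label{eq:bal1}\\
\int_0^T\sum_j\big(|v_j|+|v_j|^{3/2}\big)\dd t&\le CNY.\label{eq:bal2}
\end{align}
\end{lemma}

\begin{proof}
On $I_p(\sigma_p)$ we have $|\frac{\mathrm d}{\mathrm dt}\rho_p^2+4|\le4\rho_p\sigma_p^{-1/4}$. Since $\sqrt6\,\sigma_p^{1/4}<\frac12$, a continuity argument backward from $t_p$ shows that $\rho_p\sigma_p^{-1/4}\le\frac12$ on the whole interval. Consequently,
\[
2(t_p-t)\le\rho_p^2\le6(t_p-t),\qquad|v_j|\le\frac3{2\rho_p}\le\frac2{\sqrt{t_p-t}}\qquad\text{on }I_p(\sigma_p).
\]
It follows that
\begin{equation}\label{eq:terminal}
\int_{I_p(\sigma_p)}|v_j||F_j|\dd t\le1,\qquad\int_{I_p(\sigma_p)}|v_j|^{3/2}\dd t\le2 .
\end{equation}

Let $\tilde E(t)$ be the energy of the vortices alive at time $t$, with the term $\log\rho_p$ omitted for each pair that is terminal at that time. At time $t_p$ the interaction of the colliding pair with all other vortices tends to zero, so the collision causes no jump of $\tilde E$. At the left endpoint $s_p$ of $I_p(\sigma_p)$, omitting the pair changes $\tilde E$ by $\log(1/\rho_p(s_p))$. If $s_p=t_p-\sigma_p$, this is at most $\frac12\log(1/\sigma_p)$. Otherwise $s_p=0$, and the sum of these contributions is at most $\cK(z(0))$. Away from these finitely many times,
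\[
\frac{\mathrm d\tilde E}{\mathrm dt}=-\sum_{j\text{ not terminal}}|v_j|^2-\sum_{j\text{ terminal}}v_j\cdot F_j .
\]
No vortex is terminal at time $T$. Integrating and using \eqref{eq:terminal}, Lemma \ref{lem:onsager} and \eqref{eq:hyp}, we find
\begin{align*}
\int_0^T\sum_{j\text{ not terminal}}|v_j|^2\dd t&\le E(z(0))-E(z(T))+KN+\tfrac12\Theta N+N\\
&\le CN(K+\Lambda+\Theta).
\end{align*}
Each vortex is terminal for less than one unit of time, so \eqref{eq:bal1} follows. For \eqref{eq:bal2} we use $|v|+|v|^{3/2}\le2+2|v|^2$ outside the terminal intervals and \eqref{eq:terminal} inside them.
\end{proof}

\subsection{Upper bound for the field}
Let $\nu^*(x)$ be the number of vortices whose path over $[0,T]$ comes within distance $4$ of $x$.

\begin{lemma}\label{lem:field}
There is a function $h\ge0$ with $\int_\C h\dd x\le CNY^3$ such that, for almost every $x$,
\[
\nu^*(x)+\sup_{0\le t\le T}|\cE(x,t)|\le2+h(x).
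\]
\end{lemma}

\begin{proof}
Let $L_j$ be the length of the path of vortex $j$ over $[0,T]$. By \eqref{eq:bal2},
\begin{equation}\label{eq:length}
\int\nu^*\dd x\le C\sum_j(1+L_j)\le CNY .
\end{equation}

We next bound the local density $\nu(\cdot,t):=\sum_j\one_{B_1(z_j(t))}$. The last term of $\cK$ counts the pairs at distance at most $2$, so $\|\nu(\cdot,0)\|_2^2\le CKN$. For $i\ge0$, let $\nu_i$ be the part of $\nu$ coming from the vortices with $2^i\le1+L_j<2^{i+1}$. Then $\|\nu_i(\cdot,t)\|_1\le C2^{-i}NY$ by \eqref{eq:length}. Moreover,
\[
\nu_i(x,t)\le\#\{j:|z_j(0)-x|\le2^{i+1}\}\le\frac1\pi\int_{B_{2^{i+2}}(x)}\nu(y,0)\dd y,
\]
so Young's convolution inequality gives $\|\nu_i(\cdot,t)\|_2^2\le C16^iNY$. By H\"older's inequality,
\[
\int\nu_i^{9/8}\dd x\le\Big(\int\nu_i\dd x\Big)^{7/8}\Big(\int\nu_i^2\dd x\Big)^{1/8}\le C2^{-3i/8}NY.
\]
Summing the $L^{9/8}$-norms over $i$, we obtain $\int\nu(x,t)^{9/8}\dd x\le CNY$ for all $t\le T$.

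Now let $b:=27/26$, $J:=\sum_j|v_j|\one_{B_1(z_j)}$ and $J_1:=\sum_j|v_j|^{3/2}\one_{B_1(z_j)}$. H\"older's inequality gives $J\le\nu^{1/3}J_1^{2/3}$, and hence
\[
J^b\le(\nu^{9/8})^{4/13}J_1^{9/13}\le\nu^{9/8}+J_1 .
\]
We have $\bar\partial\kappa=\one_{B_1(0)}$ and $\partial\kappa=\mathcal B\one_{B_1(0)}$, where $\mathcal B$ is the Beurling transform. Therefore
\[
\partial_t\cE=-\mathcal B\Big(\sum_jq_jv_j\one_{B_1(z_j)}\Big)-\sum_jq_j\bar v_j\one_{B_1(z_j)} .
\]
The operator $\mathcal B$ is bounded on $L^b(\C)$, see \cite[Chapter 4]{AIM}, so $\|\partial_t\cE\|_b\le C\|J\|_b$. By \eqref{eq:bal2}, the function $U:=\int_0^T|\partial_t\cE|\dd t$ satisfies
\[
\int U^b\dd x\le CT^{b-1}\int_0^T\!\!\int\big(\nu^{9/8}+J_1\big)\dd x\dd t\le CT^{b-1}(TNY+NY)\le CNY^3 .
\]
Since $\sup_t|\cE(\cdot,t)|\le|\cE(\cdot,0)|+U$, we may take $h:=\nu^*+|\cE(\cdot,0)|^2+U^b$.
\end{proof}

\subsection{Upper bound for the dissipation}

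\begin{proof}[Proof of Proposition \ref{prop:diss}]
Let $s=2^{-i}$ with $i\ge10$, and put $\eta:=s^{1/16}$. We claim that
\begin{equation}\label{eq:count}
\#\{p:\ d_p\ge\eta,\ \sigma_p<s\}\le Cs^{1/16}NY^3 .
\end{equation}
The points $x_p$ with $d_p\ge\eta$ are $\eta$-separated. Call such a collision \emph{calm} if, throughout $I_p(s)$, its two vortices stay in $B_{\eta/4}(x_p)$ and all others stay outside $B_{\eta/2}(x_p)$.

At time $t_p$ the two vortices are at $x_p$. All others, including those annihilated earlier, are outside $B_\eta(x_p)$. So if $p$ is not calm, some vortex travels a distance at least $\eta/4$ inside $B_\eta(x_p)$ during $I_p(s)$. By H\"older's inequality, this part of its path contributes at least $(\eta/4)^{3/2}s^{-1/2}$ to $\int|v_j|^{3/2}\dd t$. The discs $B_\eta(x_p)$ have bounded overlap. By \eqref{eq:bal2}, at most $C\eta^{-3/2}s^{1/2}NY$ of our collisions are not calm.

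Let $p$ be calm, and let $j$ be one of its vortices. The function $\chi*\kappa$ is bounded by one and equals $1/x$ for $|x|\ge2$. Hence on $I_p(s)$ we have
\begin{align*}
|F_j|&\le|(\chi*\cE)(z_j)|+\Big(1+\frac4\eta\Big)\,\#\{k:|z_k-z_j|<2\}\\
&\le\frac C\eta\Big(1+\int_{B_2(x_p)}h\dd x\Big).
\end{align*}
Here we used Lemma \ref{lem:field} and the fact that the number of such $k$ is at most $\nu^*(x)$ for every $x\in B_1(x_p)$. If $\sigma_p<s$, then \eqref{eq:sigma} fails, so the last bracket is at least $c\eta s^{-1/4}$. On the other hand, by $\eta$-separation, the sum of these brackets over $p$ is at most $N+C\eta^{-2}\int h\dd x\le C\eta^{-2}NY^3$. Thus at most $C\eta^{-3}s^{1/4}NY^3$ calm collisions have $\sigma_p<s$. This proves \eqref{eq:count}.

Since $\log_2(1/\sigma_p)=10+\#\{i\ge10:\sigma_p<2^{-i}\}$, it follows from \eqref{eq:count} and \eqref{eq:hyp} that
\begin{align*}
N\Theta&\le10N+\sum_{i\ge10}\#\{p:d_p<2^{-i/16}\}+N\sum_{i\ge10}\min\{1,C2^{-i/16}Y^3\}\\
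&\le CN(\Lambda+\log Y).
\end{align*}
Now $\log Y\le\log T+\log(K+\Lambda)+\log(1+\Theta)$, and $\Theta$ is finite. Absorbing the last term, we obtain $\Theta\le C(\Lambda+\log K+\log T)$. Inserting this into \eqref{eq:bal1} completes the proof.
\end{proof}

\section{Decay of the vortex density for typical initial data}\label{sec:main}

We first prove a bound which holds simultaneously for all times, outside an exponentially small set of initial data.

\begin{theorem}\label{thm:main1}
There are universal constants $\alpha\in(0,1)$ and $C>0$ such that the following holds. For every even $N$ and every $M\ge1$ there is a Borel set $\cX_M\subset\C^N$ with $\Gamma(\cX_M)\le e^{-MN}$, such that every $z\notin\cX_M$ is regular and satisfies
\[
n(t)\le CN\left(\frac{M+\log(\cK(z)/N)}{\log t}\right)^{\alpha}\qquad\text{for all }t>1 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the exceptional set.} On configurations of $n$ vortices define
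\[
\Phi_s:=3^{-n}s^{\beta n}\one_{\cS_s},\qquad\Psi:=5^{-n}\prod_jr_j^{-1/7}.
\]
By Proposition \ref{prop:thin} and \eqref{eq:rj}, both functions are admissible in Proposition \ref{prop:liouville}. For regular initial data put
\[
W(s):=(\Phi_s+\Psi)(z(s))\prod_{t_p\le s}\frac1{(1+t_p)^2d_p^+},\qquad Z:=\int_1^\infty W(s)\,\frac{\mathrm ds}{s^{1+\beta}} .
\]
Then $\int Z\dd\Gamma\le2\beta^{-1}e^{5N}$. We also have $\int\exp(\sum_j|z_j|^2/2N)\dd\Gamma=2^N$. Let $\cX_M$ be the set of data which are not regular or violate one of the inequalities
\begin{equation}\label{eq:good}
Z\le e^{C_1MN},\qquad\sum_j|z_j|^2\le C_1MN^2 .
\end{equation}
By Theorem \ref{thm:wp} and Markov's inequality, $\Gamma(\cX_M)\le e^{-MN}$ if $C_1$ is large enough.

Fix $z\notin\cX_M$ and let $K:=\cK(z)/N\ge1$. By \eqref{eq:virial}, the second inequality in \eqref{eq:good} holds for the living vortices at all times. By the first one, for every $t\ge1$,
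\begin{equation}\label{eq:typical}
W(s)\le16\,t^\beta e^{C_1MN}\qquad\text{for all $s\in[t,2t]$ outside a set of measure $t/4$.}
\end{equation}
Let $u_0:=C_2(M+\log K)$, where $C_2$ is a large universal constant. In Steps 2 and 3 we assume that $t\ge e^{u_0}$.

\medskip
\emph{Step 2: most vortices are slow.} By \eqref{eq:typical}, there is $T\in[2t,4t]$ which is not a collision time and satisfies $W(T)\le16(2t)^\beta e^{C_1MN}$. We keep only the term $\Psi$ in $W(T)$, take logarithms, and use $t_p\le T$ and \eqref{eq:dp}. This shows that \eqref{eq:hyp} holds with $\Lambda=C(M+\log t)$. Proposition \ref{prop:diss} then gives
\[
\int_t^{2t}\#\{j:|v_j(s)|>s^{-1/4}\}\dd s\le C\sqrt t\,N(K+M+\log t)\le\tfrac12Nt^{3/4},
\]
provided $C_2$ is large. Together with \eqref{eq:typical}, this yields a time $s\in[t,2t]$ with
\begin{equation}\label{eq:s}
\#\{j:|v_j(s)|>s^{-1/4}\}\le Nt^{-1/4},\qquad W(s)\le16\,t^\beta e^{C_1MN}.
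\end{equation}

\medskip
\emph{Step 3: an integral inequality.} Suppose that $n(2t)\ge\max\{8,Nt^{-1/32}\}$. Then $n:=n(s)$ satisfies the same lower bound. By \eqref{eq:s}, at most $t^{-7/32}n$ vortices violate the first condition in \eqref{eq:slow} at time $s$. By \eqref{eq:good}, the number violating the second is at most
\[
\frac{C_1MN^2}{\beta t^{1/8}n}\le\frac{C_1M}{\beta}\,t^{-1/16}\,n .
\]
For $C_2$ large both numbers are at most $n/4$, so $z(s)\in\cS_s$. We now keep only the term $\Phi_s$ in $W(s)$ and use $d_p^+\le1$. Then \eqref{eq:s} gives
\begin{equation}\label{eq:key}
\beta\,(n(2t)-1)\log t\le CMN+2\sum_{t_p\le2t}\log(1+t_p).
\end{equation}

Write $y(u):=n(e^u)/N$ and $u:=\log(2t)$. Each collision removes two vortices, so
\[
2\sum_{t_p\le2t}\log(1+t_p)\le N\log2+N\int_0^u\big(y(u')-y(u)\big)\dd u' .
\]
Since $n(2t)-1\ge n(2t)/2$ and $\log t\ge u/2$, we deduce from \eqref{eq:key} that
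\begin{equation}\label{eq:gronwall}
\Big(1+\frac\beta4\Big)\,u\,y(u)\le C_3M+\int_0^uy(u')\dd u'=:V(u).
\end{equation}
If instead $n(2t)<Nt^{-1/32}$, then $u\,y(u)\le C$, and \eqref{eq:gronwall} holds again for $C_3$ large enough. Hence \eqref{eq:gronwall} is valid whenever $u\ge u_1:=u_0+1$ and $n(e^u)\ge8$.

\medskip
\emph{Step 4: conclusion.} Let $\alpha:=\beta/(4+\beta)$, and suppose that $u\ge u_1$ and $n(e^u)\ge8$. Since $n$ is non-increasing, \eqref{eq:gronwall} holds on the whole interval $[u_1,u]$. It says that the logarithmic derivative of $V$ at almost every $u'$ in this interval is at most $(1-\alpha)/u'$. As $y\le1$, we have $V(u_1)\le Cu_1$. Therefore
\[
y(u)\le\frac{V(u)}u\le\frac{V(u_1)}{u}\Big(\frac u{u_1}\Big)^{1-\alpha}\le C\Big(\frac{u_1}u\Big)^\alpha ,
\]
which is the asserted bound. For $0<u\le u_1$ the bound is trivial. Finally, if $0<n(e^u)<8$, then \eqref{eq:virial} and \eqref{eq:good} give $e^u\le C_1MN^2$. In this case $u\le CMN$, so $N(M/u)^\alpha\ge c$, and the bound holds after enlarging $C$.
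\end{proof}

\begin{theorem}\label{thm:main2}
Assume {\rm(A1)} and {\rm(A2)}. Then the initial configuration is almost surely regular, and
\[
\EE\,n(t)\le CN\left(\frac{H_0+\log K_0}{\log t}\right)^{\alpha}\qquad\text{for all }t>1,
\]
where $C$ is universal and $\alpha$ is as in Theorem \ref{thm:main1}.
\end{theorem}

\begin{proof}
Regularity follows from Theorem \ref{thm:wp}. Let $M(z)$ be the least positive integer $M$ with $z\notin\cX_M$. Since $\Gamma(M(z)\ge M)\le e^{-(M-1)N}$ and $N\ge2$,
\[
\int e^{NM(z)/2}\dd\Gamma\le\sum_{M\ge1}e^{NM/2-(M-1)N}\le e^N .
\]
The entropy inequality $\int fg\dd\Gamma\le\int f\log f\dd\Gamma+\log\int e^g\dd\Gamma$, applied to $g=NM(z)/2$, gives $\EE\,M(z)\le2H_0+2$. We apply Theorem \ref{thm:main1} with $M=M(z)$, take expectations, and use the concavity of $x\mapsto x^\alpha$ and of the logarithm.
\end{proof}

\begin{remark}
By Proposition \ref{prop:initial} (1), any configuration satisfying \eqref{eq:a} with bounded $K$ loses most of its vortices, in expectation, by time $\varepsilon^{-C}$ after a random perturbation of size $\varepsilon$, uniformly in $N$. This applies in particular to the stalled configurations of part (3). For independent points the energy per vortex grows like $\log N$, and Theorem \ref{thm:main2} gives the bound $C(\log(2+\log N)/\log t)^\alpha$ for the surviving fraction.
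\end{remark}

\begin{remark}
The rate is logarithmic because we use the smallness of the velocities at a single time, which gains only a power of $t$ in volume per vortex. Remaining near an unstable equilibrium for a long time should cost exponentially more, and this suggests a route to an algebraic rate. We have not been able to carry it out.
\end{remark}

\appendix

\section{Proof of Proposition \ref{prop:initial}}

\begin{proof}
(1) The discs $B_\varepsilon(a_j)$ are disjoint. Hence the Lebesgue density of the relabeled configuration is at most $(\pi\varepsilon^2)^{-N}((N/2)!)^{-2}$. On its support $|z_j|^2\le3KN$. Since $(N/2)!\ge(N/2e)^{N/2}$, we obtain $f\le(2e^{1+3K}\varepsilon^{-2})^N$, which gives (A1).

The quantity $\cK$ is invariant under the relabeling, so for (A2) we may assume that the $z_j\in B_\varepsilon(a_j)$ are independent. They are $\frac12$-separated, so the last term of $\cK$ is at most $CN$. By the mean value property, $\EE\,\kappa(x-z_j)-\kappa(x-a_j)$ vanishes for $|x-a_j|\ge2$, and it is bounded. Hence $\EE\,\cE$ differs from the field of $a$ by a function whose squared $L^2$-norm is at most $CN$. Moreover, $|\kappa(x-z_j)-\kappa(x-a_j)|\le C(1+|x-a_j|)^{-2}$, so by independence the variance of $\cE(x)$ has integral at most $CN$. Thus $\EE\,\cK\le CKN$.

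\smallskip
(2) Here $f=1$. Group the vortices into $N/2$ pairs $(j,j')$ with $q_j=1$ and $q_{j'}=-1$. The functions $\kappa(\cdot-z_j)-\kappa(\cdot-z_{j'})$ are independent and have mean zero, and their squared $L^2$-norms are at most $C\log(2+|z_j-z_{j'}|)$. Therefore $\EE\int|\cE|^2\dd x\le CN\log N$. Since $\gamma\le1/(\pi N)$, we also have $\EE\log^+(6/|z_j-z_k|)\le C/N$ for $j\ne k$.

\smallskip
(3) Place a charge $(-1)^l$ at $R_ie^{\pi\mathrm il/m}$ for $1\le i\le m$ and $0\le l<2m$, where initially $R_i=m+i$. These points are $1$-separated and lie in the closed disc of radius $2m=\sqrt{2N}$. By symmetry and uniqueness, the solution keeps this form, with time-dependent radii, until the first collision. The potential of the $i$-th ring is $-\log|(x^m-R_i^m)/(x^m+R_i^m)|$. Consequently,
\[
E=m\sum_i\log\frac{2R_i}m+2m\sum_{i<i'}\log\coth\Big(\frac m2\Big|\log\frac{R_{i'}}{R_i}\Big|\Big).
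\]
Initially $m\log(R_{i'}/R_i)\ge(i'-i)/2$ for $i<i'$, so $E(a)\le Cm^2$. Lemma \ref{lem:onsager} then gives $\cK(a)\le CN$.

As long as all $R_i\ge m/2$, every term of $E$ is non-negative and hence at most $E(a)$. The radii then stay apart, and no collision occurs. During this time the dissipation of energy gives $2m\int_0^t\dot R_i^2\dd s\le Cm^2$, and so $|R_i(t)-R_i(0)|\le C\sqrt{mt}$. Thus the condition $R_i\ge m/2$ persists for $t\le cm$, which proves $\tau(a)\ge c\sqrt N$.
\end{proof}

\end{document}
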